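# Polynomial smoothed complexity of SWAP, k-FLIP and network coordination games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the SWAP algorithm for graph bisection takes $\phi n^{O(1)}$ steps in expectation, under every pivot rule, when the weights of all vertex pairs are independent with densities at most $\phi$. The best previous bound was $\phi n^{O(\log^{10}n)}$. The theorem covers all fully perturbed constraint problems of fixed arity, with moves of fixed size. It includes coordination games on complete graphs with arbitrarily many strategies. A second theorem gives polynomial bounds for pairwise constraints on arbitrary graphs under the least-index, round-robin and random pivot rules.

## 1. Results

### The model

There are $n\ge2$ variables with values in $[q]$, where $q\ge2$. There are $m$ constraints $f_e:[q]^n\to\{0,1\}$, each depending on a set of at most $d$ variables, called its *scope*. The weights $X_e\in[-1,1]$ are independent and have densities at most $\phi$. The objective is
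$$H(x)=\sum_{e=1}^m X_ef_e(x).$$
A *$k$-run* is a sequence of points of $[q]^n$ in which each step changes at most $k$ variables and strictly increases $H$. The increase is the *gain* of the step.

Let $\mathcal F_j$ be the span of the real functions on $[q]^n$ that depend on at most $j$ variables. The instance is *complete* if
$$\mathcal F_d=\mathcal F_{d-1}+\operatorname{span}\{f_1,\dots,f_m\}.$$
The following instances are complete.

- **Cuts in the complete graph.** Here $q=d=2$ and the constraints are $\mathbf 1[x_u\ne x_v]$. The $k$-FLIP algorithm moves up to $k$ vertices per step. The SWAP algorithm for minimum bisection exchanges two vertices, so its executions are 2-runs once the weights are negated.
- **Coordination games on the complete graph.** Each payoff entry is the weight of a constraint $\mathbf 1[x_u=a,\ x_v=b]$. Better-response sequences are 1-runs, and local optima are pure Nash equilibria.
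- **Max-$d$-SAT** with a clause on every set of $d$ variables.

### Previous results

Finding a local optimum for SWAP, or for 1-FLIP on Max-Cut, is PLS-complete [SY].

*Complete instances.* Angel, Bubeck, Peres and Wei [ABPW] proved a polynomial smoothed bound for 1-FLIP. Bibak, Carlson and Chandrasekaran [BCC] improved it to $O(\phi n^{7.83})$. For SWAP and 2-FLIP, the best bound is $\phi n^{O(\log^{10}n)}$, due to Chen, Guo, Vlatakis-Gkaragkounis and Yannakakis [CGVY]. Their 2-FLIP result mildly restricts the pivot rule.

Boodaghians, Kulkarni and Mehta [BKM] proved a polynomial bound for coordination games with fixed $q$. They posed the polynomial smoothed complexity of 2-FLIP as an open question, as a route to unbounded $q$. I know of no earlier subexponential bound for complete instances with $k\ge3$ or $d\ge3$.

*Arbitrary graphs.* Etscheid and Röglin [ER] proved the bound $\phi n^{O(\log n)}$ for 1-FLIP. Chen et al. [CGVYZ] improved it to $\phi n^{O(\sqrt{\log n})}$ and extended it to Boolean Max-2-CSP. Polynomial bounds are known for logarithmic degree [ET] and small arboricity [S]. For coordination games with fixed $q$, the bound in [BKM] is quasipolynomial. Michel and Scott [MS] constructed sparse graphs on which smoothed 3-FLIP has runs of length $2^{\Omega(\sqrt n)}$.

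### New results

All implied constants are absolute. They are large and have not been optimized.

**Theorem 1.** *Let $d\ge2$ and $k\ge1$. In a complete instance, the expected length of the longest $k$-run is at most*
$$\phi\,\bigl(m(nq)^{d+k}\bigr)^{O(d)}.$$

In particular, the following bounds hold for every pivot rule and every starting point, even if these depend on the weights.

| Complete instance | Previous bound | Theorem 1 |
|---|---|---|
| SWAP and 2-FLIP | $\phi n^{O(\log^{10}n)}$ | $\phi n^{O(1)}$ |
| $k$-FLIP, $k\ge3$ | exponential | $\phi n^{O(k)}$ |
| Coordination games | polynomial for fixed $q$ | $\phi(nq)^{O(1)}$ |
| Max-$d$-SAT, distinct clauses, single flips, $d\ge3$ | exponential | $\phi n^{O(d^2)}$ |

By [MS], completeness cannot be dropped from Theorem 1. It can be dropped for single moves and pairwise constraints under several standard pivot rules.

A *move type* $(v,a,b)$, with $a\ne b$, changes variable $v$ from $a$ to $b$. It is *available* when $x_v=a$. A *scan rule* specifies an order of the move types as a function of the step number and the previous move type, independently of the weights. Each step performs the first available improving type.

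Least-index and round-robin pivoting are scan rules. Choosing a uniformly random improving move is a mixture of scan rules, obtained by drawing an independent random order for each step.

**Theorem 2.** *Consider any instance with $d=2$, complete or not, and any scan rule. The expectation of the maximum number of steps over all starting points is at most $\phi\,(nmq)^{O(q^2)}$.*

Thus, on arbitrary graphs, pure equilibria of coordination games with fixed $q$ can be found in smoothed polynomial time. So can local optima of Max-2-SAT and Max-Cut. Theorem 2 does not cover every pivot rule. For example, it leaves steepest ascent on arbitrary graphs open.

### Method

We use the framework of [BCC], which builds on [ER, ABPW]. One finds a critical stretch of a slowly improving run and cancels the variables that do not move in it. Each unit of the remaining rank costs a factor $\phi\varepsilon$ in probability, and one takes a union bound over the stretches.

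Earlier union bounds pay for every step they describe, so they need rank proportional to length. We pay essentially only for steps that increase the rank, and reconstruct the others from linear relations. The critical stretch may therefore be polynomially longer than its rank.

## 2. From slow chunks to running time

Fix $L$. The *$i$th chunk* of a run consists of steps $(i-1)L+1,\dots,iL$. It is *$\varepsilon$-slow* if all these steps exist and their total gain is at most $\varepsilon$.

**Lemma 3.** *Consider a family of runs depending on $X$. Suppose that, for every $i$ and $\varepsilon>0$, the probability that some run in the family has an $\varepsilon$-slow $i$th chunk is at most $\Gamma\phi\varepsilon$. Then the expected maximum length is at most*
$$2L\bigl(1+2\Gamma\phi m(1+n\ln q)\bigr).$$

*Proof.* A run gains at most $m$ in total. If it has at least $2jL$ steps, then at least $j$ of its first $2j$ chunks are $(m/j)$-slow. By Markov's inequality, such a run exists with probability at most $2\Gamma\phi m/j$. Every run has fewer than $q^n$ steps, so summing over $j\le q^n$ gives the bound. ∎

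We will also use that $\phi\ge1/2$, and that a probability bounded by $\sum_{R\ge1}z^R$ is at most $2z$.

## 3. Critical subtrees

For $P\subseteq[q]^n$, let $h_j(P)$ be the dimension of the restriction $\mathcal F_j|_P$. Write
$$h=h_{d-1},\qquad \delta=\frac1{1000d}.$$
The function $h_j$ is monotone and subadditive under unions, and $h_j(P)\le\min\{|P|,(nq)^j\}$. Since $d\ge2$, we have $h(P)\ge2$ whenever $|P|\ge2$.

The rank that survives cancellation will be $h_d-h$. The next lemma describes what happens when it is small. The proof uses linear versions of Petridis's argument [P] and of the transform behind Kneser's theorem; see [BL, MZ] for such versions.

**Lemma 4.** *If $h_d(P)\le(1+\delta)h(P)$, then any disjoint $P',P''\subseteq P$ satisfy*
$$h(P')+h(P'')\le\tfrac76\,h(P).$$

*Proof.* Work in the algebra $\mathbb R^P$. A product of subspaces means the span of the pointwise products. Put $V=\mathcal F_1|_P$. Then $1\in V$, the space $V$ generates $\mathbb R^P$ as an algebra, and $V^j=\mathcal F_j|_P$. Put
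$$A=V^{d-1},\qquad a=\dim A,\qquad \eta=\frac1{40d},\qquad \kappa=1+\eta .$$

*Step 1: a large subspace that grows slowly.* Choose a subspace $W\subseteq A$ minimizing $\dim VW-\kappa\dim W$. Comparison with $A$ gives $-\eta\dim W\le(\delta-\eta)a$, so
$$a-\dim W\le0.04\,a. \tag{1}$$
Comparison with any subspace $W'\subseteq W$ gives
$$\dim VW-\dim VW'\le\kappa(\dim W-\dim W'). \tag{2}$$

Let $C$ be any subspace, with basis $c_1,c_2,\dots$. Define
$$C_i=\operatorname{span}(c_1,\dots,c_i),\qquad W_i=\{w\in W:c_iw\in C_{i-1}W\}.$$
Then $\dim C_iW-\dim C_{i-1}W=\dim W-\dim W_i$. Multiplication by $c_i$ maps $VW$ onto $VC_iW/VC_{i-1}W$ and annihilates $VW_i$. By (2),
$$\dim VC_iW-\dim VC_{i-1}W\le\kappa\,(\dim C_iW-\dim C_{i-1}W).$$
Summing over $i$ gives $\dim VCW\le\kappa\dim CW$. Taking $C=V^0,V^1,\dots,V^{d-1}$ in turn, we obtain
$$\dim V^dW\le\kappa^d\dim W\le1.026\dim W. \tag{3}$$

*Step 2: the transform.* Consider pairs of subspaces $(M,D)$ with
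$$W\subseteq M,\qquad 1\in D\subseteq A,\qquad MD\subseteq WA,\qquad \dim M+\dim D=\dim W+a.$$
The pair $(W,A)$ qualifies. Choose a pair with $\dim M$ maximal.

For $u\in M$, put $M'=M+uD$ and $D'=\{y\in D:uy\in M\}$. Then $1\in D'$ and
$$M'D'\subseteq MD'+D(uD')\subseteq MD.$$
Rank–nullity for the map $y\mapsto uy+M$ on $D$ gives $\dim M'+\dim D'=\dim M+\dim D$. So $(M',D')$ also qualifies, and maximality forces $uD\subseteq M$. Hence $DM=M$. Note also that $M\subseteq VM\subseteq V^dW$.

*Step 3: decomposing $P$.* Call two points equivalent if every function in $D$ agrees on them. The indicators of the classes lie in the algebra generated by $D$. Therefore $M=\bigoplus_iM_i$, where $M_i$ is supported on class $i$.

Call class $i$ *bad* if $VM_i\ne M_i$. There are at most $\dim VM-\dim M$ bad classes. Let $Z_1$ be their union. Functions in $D$ are constant on each class, so by (3),
$$h(Z_1)\le(a-\dim D)+(\dim VM-\dim M)=\dim VM-\dim W\le0.026\,a.$$

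For any other class, $M_i$ is closed under multiplication by $V$, and hence by all of $\mathbb R^P$. So $M_i$ consists of all functions supported on some subset $Q_i$ of the class. The union $Q$ of these subsets satisfies $|Q|\le\dim M\le1.026\,a$.

On $Z_0=P\setminus(Q\cup Z_1)$, all of $M$ vanishes, and so does $W$. Thus (1) gives $h(Z_0)\le0.04\,a$.

Since $P'$ and $P''$ are disjoint,
$$h(P')+h(P'')\le|Q|+2h(Z_0)+2h(Z_1)\le1.158\,a\le\tfrac76a. \qquad∎$$

Set $T=(nq)^{2d}$.

**Lemma 5.** *Every tree whose vertices are $T$ distinct points of $[q]^n$ has a subtree whose vertex set $P$ satisfies $h_d(P)>(1+\delta)h(P)$.*

*Proof.* Suppose not. We show by induction on $t$ that every subtree $P$ with $t\ge1$ edges satisfies $h(P)-1\ge\sqrt t$. The case $t=1$ is clear.

A tree with $t\ge2$ edges is the union of two subtrees $P',P''$ that share exactly one vertex and have at least $t/3$ edges each. Indeed, every branch at a centroid has at most $2t/3$ edges. Take a branch with at least $t/3$ edges if there is one. Otherwise, collect branches until their total first reaches $t/3$.

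Apply Lemma 4 with the shared vertex removed from $P''$. Since $h(P)\ge2$,
$$(h(P')-1)+(h(P'')-1)\le\tfrac76h(P)-1\le\tfrac43\,(h(P)-1).$$
By induction and concavity, the left side is at least $(\sqrt{1/3}+\sqrt{2/3})\sqrt t>\frac43\sqrt t$. This completes the induction.

For the whole tree we get $h\ge1+\sqrt{T-1}\ge(nq)^d$, contradicting $h\le(nq)^{d-1}$. ∎

## 4. Proof of Theorem 1

Call two points *adjacent* if they differ in at most $k$ variables. We show that thin level sets of $H$ have only small connected components.

**Proposition 6.** *Let the instance be complete, and put $N=T(m+2)(nq)^{2k}$. The probability that $H$ varies by at most $\varepsilon$ on some connected set of $T$ points is at most $2N^{1002d}\phi\varepsilon$.*

The points of a run are distinct. So Theorem 1 follows from Proposition 6 and Lemma 3 with $L=T$.

*Proof.* **Rounding.** Put $Y_e=\lfloor X_e/\varepsilon\rfloor$ and $G=\sum_eY_ef_e$. The integers $Y_e$ are independent, and each takes any given value with probability at most $\phi\varepsilon$. Also $0\le H/\varepsilon-G\le m$.

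Suppose the connected set exists. For some integer $c$, it lies in
$$\Lambda=\{x:G(x)-c\in\{0,1,\dots,m+1\}\}.$$

**Choosing a tree.** In the graph induced on $\Lambda$, let $r$ be the least radius for which some ball has at least $T$ points. Then $1\le r\le T$, and
$$\text{every ball of radius }r-1\text{ in }\Lambda\text{ has fewer than }T\text{ points.} \tag{4}$$
Breadth-first search gives a tree in $\Lambda$ with $T$ vertices and depth at most $r$. Take the subtree $P$ given by Lemma 5, and root it at its vertex $z$ of least depth.

For a set $B$ of points, let $\operatorname{cl}(B)$ consist of the points $x$ for which there are reals $\alpha_b$ with
$$F(x)=\sum_{b\in B}\alpha_bF(b)\qquad\text{for all }F\in\mathcal F_d.$$
List $P$ in order of depth, and keep each point that is not in the closure of the earlier points. Let $B=\{b_1=z,b_2,\dots,b_s\}$ be the kept points. Then $s=h_d(P)$ and $\mathcal F_d|_B=\mathbb R^B$.

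Put $R=s-h(B)$. Since $h(B)\le h(P)<s/(1+\delta)$, we have
$$R\ge1,\qquad s\le1001\,dR. \tag{5}$$

Let $S$ be the set of variables that are not constant on $P$. For $v\in S$, consider the first listed point with $x_v\ne z_v$. It is kept, as the function $\mathbf 1[x_v\ne z_v]$ shows, and it differs from its parent at $v$. Hence $1\le|S|\le ks$.

**A short record.** Let $\Omega$ be the set of points that agree with $z$ outside $S$, and identify $\Omega$ with $[q]^S$. Adjacency and the spaces $\mathcal F_j|_\Omega$ do not depend on the values outside $S$.

We record $r$, $S$, $z|_S$ and the numbers $w_j=G(b_j)-c$. We then add enough to recover $b_2|_S,\dots,b_s|_S$ in turn.

Suppose $b_1|_S,\dots,b_{j-1}|_S$ are known. They determine $\Omega\cap\operatorname{cl}(b_1,\dots,b_{j-1})$ as a subset of $[q]^S$. Since $G-c\in\mathcal F_d$, the numbers $w_1,\dots,w_{j-1}$ determine $G-c$ on this set. So the record so far determines
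$$\Lambda_j=\Lambda\cap\Omega\cap\operatorname{cl}(b_1,\dots,b_{j-1})$$
as a subset of $[q]^S$, with no further knowledge of the weights.

All proper ancestors of $b_j$ in $P$ lie in $\Lambda_j$. The parent of $b_j$ therefore lies in the ball of radius $r-1$ about $z$ in the graph induced on $\Lambda_j$. By (4), this ball has fewer than $T$ points. We record the parent's lexicographic index in the ball, and the step from the parent to $b_j$.

For a given $s$, the numbers of choices are at most:

- $T^s$ for $r$ and the $s-1$ indices;
- $(nq)^{ks}$ for $S$ and $z|_S$;
- $(nq)^{ks}$ for the steps;
- $(m+2)^s$ for the values $w_j$.

So there are at most $N^s$ records of size $s$. A record determines $S$, the restrictions of the points of $B$ to $S$, the vector $w$, and $R$.

**Probability of a record.** Fix a record that can arise. A constraint whose scope is not contained in $S$ depends on at most $d-1$ variables when restricted to $\Omega$. It therefore vanishes in the $R$-dimensional quotient
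$$\mathbb R^B\big/\,\mathcal F_{d-1}|_B,$$
whatever the values outside $S$ are. The constant $c$ vanishes there too. So if the record arises, then
$$\sum_{e:\ \operatorname{scope}(e)\subseteq S}Y_e\,f_e|_B\equiv w\pmod{\mathcal F_{d-1}|_B}. \tag{6}$$
Everything in (6) except $Y$ is determined by the record.

By completeness and $\mathcal F_d|_B=\mathbb R^B$, the vectors $f_e|_B$ in (6) span the quotient. Choose $R$ of them that form a basis, and condition on all other weights. Then (6) prescribes the remaining $R$ integers $Y_e$. So it holds with probability at most $(\phi\varepsilon)^R$.

By (5), at most $N^{1002dR}$ records have a given $R$. The total probability is at most $\sum_{R\ge1}(N^{1002d}\phi\varepsilon)^R$, which proves the proposition. ∎

## 5. Proof of Theorem 2

On an arbitrary graph, level sets can have exponentially large components. We use the scan rule, in place of (4), to reconstruct the steps that are not recorded.

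### Two lemmas

The first lemma is an adaptive form of the volume estimate in [ER, BCC].

**Lemma 7.** *A deterministic measurable procedure queries values $\langle u_1,X\rangle,\langle u_2,X\rangle,\dots$. Each $u_j\in\mathbb Z^m$ is determined by the earlier answers and is linearly independent of the earlier queries. The probability that it makes at least $R$ queries, with the first $R$ answers in $[-\varepsilon,\varepsilon]$, is at most $(2\phi\varepsilon)^R$.*

*Proof.* For a fixed integer $R\times m$ matrix $A$ of rank $R$, the vector $AX$ has density at most $\phi^R$. To see this, choose $R$ columns forming a nonsingular matrix and condition on the other weights. The determinant of that matrix has absolute value at least 1.

Let $D_A\subseteq[-\varepsilon,\varepsilon]^R$ be the set of answer sequences for which the first $R$ queries are the rows of $A$. These sets are disjoint. The probability is therefore at most
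$$\sum_A\Pr[AX\in D_A]\le\phi^R\sum_A\operatorname{vol}(D_A)\le(2\phi\varepsilon)^R. \qquad∎$$

The second is a variant of a lemma of Goemans reported in [R].

**Lemma 8.** *Let $\gamma_1,\dots,\gamma_j\in\{0,\pm1\}^m$ span a space of dimension $r$, and let $K\ge2j$ be an integer. Suppose the numbers $g_i=\langle\gamma_i,X\rangle$ are positive and satisfy $g_{i+1}\le g_i/K$. Then $j\le2r$.*

*Proof.* We have $g_i>(K-1)\sum_{l>i}g_l$. So the $K^j$ vectors $\sum_ic_i\gamma_i$ with $c_i\in\{0,\dots,K-1\}$ are distinct. They are determined by some fixed $r$ coordinates, each taking at most $2j(K-1)+1\le K^2$ values. Hence $K^j\le K^{2r}$. ∎

### A critical block

Let $L$ be the least power of 2 with $L\ge(nq^2)^2$, and put $K=2L$. Fix $i$ and $\varepsilon$. Suppose that some run of the scan rule has an $\varepsilon$-slow $i$th chunk.

For a block of consecutive steps, let $p$ be the number of move types it uses, and $\rho$ the number it uses at least twice. Some block of the chunk has
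$$\rho\ge p/3.$$
Otherwise, halving a block would multiply the total of the values $p$ by at most $4/3$. Halving down to single steps would give $L\le(4/3)^{\log_2L}nq^2<\sqrt L\,nq^2\le L$, a contradiction.

Fix such a block, and let $S$ be the set of variables that move in it.

If a type $\lambda=(v,a,b)$ takes $x$ to $x'$, its *gain vector* is
$$\gamma(x,\lambda)=(f_e(x')-f_e(x))_e\in\{0,\pm1\}^m.$$
It is supported on the set $E_v$ of constraints whose scope contains $v$. Write $\gamma_t$ for the gain vector of step $t$, and $g_t=\langle\gamma_t,X\rangle$.

We use two kinds of vectors.

1. *Differences* $\gamma(x,\lambda)-\gamma(y,\lambda)$, where $\lambda$ is used in the block and is available at the points $x,y$ of the block.
2. *Cycle vectors*, as in [BCC, BKM]. For each variable $v$ with a repeated type, take the first repetition of one of its types. Let $c_v$ be the sum of the gain vectors of the moves of $v$, from the first use of that type up to but excluding the second. These moves return $v$ to its earlier value. We have $0<\langle c_v,X\rangle\le\varepsilon$, so $c_v\ne0$.

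In both cases, the coordinate of every constraint involving a variable outside $S$ cancels. So both kinds of vectors can be computed from the values on $S$ alone.

Let $U_\lambda$ be the span of the differences between the actual uses of $\lambda$ in the block. Let $U$ be the span of all the $U_\lambda$ and all the $c_v$, and put $R=\dim U\ge1$. We claim that
$$\sum_v\dim(U\cap\mathbb R^{E_v})\le2R.$$
Indeed, the dimension of a subspace equals the number of positions that occur as the first nonzero coordinate of one of its vectors. Each such position for $U\cap\mathbb R^{E_v}$ is also one for $U$, and it lies in $E_v$. Every position lies in at most two sets $E_v$, which proves the claim.

Each variable has at most $q^2$ types, and each $c_v$ is a nonzero vector of $U\cap\mathbb R^{E_v}$. It follows that
$$\sum_\lambda\dim U_\lambda\le2q^2R,\qquad |S|\le p\le3\rho\le6q^2R. \tag{7}$$

### Simulating the block

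With probability at least $1-\phi\varepsilon$, no $\gamma\in\{0,\pm1\}^m$ satisfies $0<\langle\gamma,X\rangle<3^{-m}\varepsilon$. Assume this holds. Every gain $g_t$ in the block then has an estimate
$$\hat g_t\in\{\varepsilon(1-1/K)^j:0\le j\le2mK\}\quad\text{with}\quad0\le g_t-\hat g_t\le g_t/K. \tag{8}$$

We describe a simulator that accesses $X$ only through queries as in Lemma 7. Its *advice* consists of:

- the position and length of the block within the chunk;
- the move type preceding the block, if any;
- the set $S$ and its initial values;
- a list of *hints* $(t,\lambda_t,\hat g_t)$, giving the type and estimated gain of certain steps.

Since $i$ is fixed, the simulator knows the scan order at each step.

It maintains the current values on $S$ and the span $U'$ of its queries. It thus knows $\langle u,X\rangle$ for every $u\in U'$. For each type $\lambda$ already used, it also keeps one use $\tau$ as the *reference* of $\lambda$, together with $\hat g_\tau$.

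If such a type is available at the current point $x$, the simulator can compute $u_\lambda=\gamma(x,\lambda)-\gamma_\tau$. Call $\lambda$ *certified* if
$$u_\lambda\in U'\qquad\text{and}\qquad\hat g_\tau+\langle u_\lambda,X\rangle>0.$$
A certified type is improving, because $\hat g_\tau\le g_\tau$.

At step $t$ the simulator acts as follows.

1. If there is no hint, it performs the first certified type in the scan order.
2. If the hinted type $\lambda$ has no reference, it makes step $t$ the reference and performs $\lambda$.
3. If the hinted type $\lambda$ has a reference, it queries $u_\lambda$ unless $u_\lambda\in U'$. If $\lambda$ is then still not certified, it makes step $t$ the new reference. It performs $\lambda$.

At the end, it queries in turn each $c_v$ that is not yet in $U'$. It halts if an instruction is ever impossible.

Give a hint exactly at the steps where the true move is not certified. Then the simulation is correct. At any other step, the true move is certified and is the first improving type, so it is also the first certified type.

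All queries lie in $U$. Every use of a type, after its first, differs from an earlier use by a vector of $U'$. So $U'=U$ at the end, and exactly $R$ queries are made. Each answer is a difference of two gains or a value $\langle c_v,X\rangle$. Hence all answers lie in $[-\varepsilon,\varepsilon]$.

### Counting the advice

Every hint causes a query or sets a reference. When step $t$ replaces the reference $\tau$ of a type $\lambda$, we have $\hat g_\tau+\langle u_\lambda,X\rangle\le0$. By (8),
$$0<g_t=g_\tau+\langle u_\lambda,X\rangle\le g_\tau-\hat g_\tau\le g_\tau/K.$$
The type has at most $L=K/2$ successive references. Their gain vectors span a space of dimension at most $\dim U_\lambda+1$. By Lemma 8, there are in fact at most $2(\dim U_\lambda+1)$ of them. By (7), the number of hints is at most
$$R+2\sum_\lambda\dim U_\lambda+2p\le17q^2R.$$

The advice thus consists of $O(q^2R)$ items, each with $(nmq)^{O(1)}$ possible values. For each fixed advice, Lemma 7 bounds by $(2\phi\varepsilon)^R$ the probability of obtaining $R$ answers in $[-\varepsilon,\varepsilon]$.

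The probability that some run has an $\varepsilon$-slow $i$th chunk is therefore at most
$$\phi\varepsilon+\sum_{R\ge1}\bigl((nmq)^{O(q^2)}\phi\varepsilon\bigr)^R,$$
and hence at most $(nmq)^{O(q^2)}\phi\varepsilon$. Lemma 3 completes the proof of Theorem 2. ∎
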